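# Universality of the true self-repelling motion: site repulsion and finite-range interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the "true" self-avoiding walk of Amit, Parisi and Peliti on $\mathbb Z$, in its original discrete-time form with site repulsion and started from its stationary local time profile, moves on the scale $n^{2/3}$ and converges to the true self-repelling motion of Tóth and Werner. The same holds for every finite-range site or bond interaction with positive Fourier transform. This proves, in the stationary regime, the universality conjectured by Erschler, Tóth and Werner. The main step is a joint Ray–Knight theorem whose proof uses no Markov property of the family of local time profiles in the space variable.

## 1. Introduction

### 1.1. Previous results

Amit, Parisi and Peliti [APP] introduced the walk that jumps to a neighbouring site $y$ with probability proportional to $e^{-\beta\ell(y)}$, where $\ell(y)$ is the local time at $y$. In one dimension its displacement has been predicted since the 1980s to be of order $n^{2/3}$; see [TV] for the history.

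Sharp results are known for modified models.

- Tóth [T] found the exponent $2/3$ for repulsion by the two adjacent *bonds*. Tóth and Vető [TV] treated a continuous-time site model by the same method.
- Tóth and Werner [TW] constructed the expected limit, the true self-repelling motion (TSRM).
- Convergence to the TSRM was proved by Newman and Ravishankar [NR] for a special discrete model, and by Kosygina and Peterson [KP] for Tóth's walk.

The functional limit theorems rest on *joint* Ray–Knight theorems, which describe the local time profiles at all inverse local times simultaneously. Aïdékon, Hu and Shi [AHS] gave such a description for perturbed Brownian motions, as a flow driven by white noise. Yu [Y] and Kosygina, Marêché, Mountford and Peterson [KMMP] recently used a flow of this kind to find the limit of polynomially self-repelling walks.

In all these models the local times have a Markov structure in the space variable, because decisions at different places are driven by independent urns or clocks. This fails for the original walk of [APP], and it fails as soon as a bond walk feels more than two bonds.

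Erschler, Tóth and Werner [ETW] considered bond walks with interaction strength $b$ for the adjacent bonds and $a$ for the next ones. They found a stationary measure for $-b/3<a<b$ and conjectured TSRM behaviour in that range. They also expected it at $a=b$, which is the site model. To my knowledge, the exponent was not known for any $a\ne0$. For the analogous Brownian polymer in its stationary regime, Tarrès, Tóth and Valkó [TTV] bounded the variance between $t^{5/4}$ and $t^{3/2}$ in the sense of Laplace transforms.

### 1.2. Results

Fix an even, finitely supported $A:\mathbb Z\to\mathbb R$ with $\hat A(\theta)=\sum_kA(k)e^{ik\theta}>0$ for all $\theta$. Let $X_0=0$ and
$$\ell_n(x)=\ell_0(x)+\#\{1\le k\le n:X_k=x\}.$$

- **Site model.** The walk jumps from $x$ to $x\pm1$ with probability proportional to $\exp(-(A*\ell_n)(x\pm1))$. The walk of [APP] is the case $A=\beta\delta_0$.
- **Bond model.** The probability is proportional to $\exp(-\frac12(A*\varphi_n)(x\pm\frac12))$, where $\varphi_n$ is $\varphi_0$ plus the number of crossings of each bond. The family of [ETW] is $A(0)=4(a+b)$, $A(\pm1)=4a$. For it, $\hat A>0$ means exactly $-b/3<a<b$.

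Let $\mu$ be the Gibbs measure on $\mathbb Z^{\mathbb Z}$ with Hamiltonian $H(\omega)=\frac12\sum_{i,j}A(i-j)\omega_i\omega_j$, obtained as the limit with zero boundary conditions. Put $\gamma_j(\omega)=\omega_j$ in the site model and $\gamma_j(\omega)=\omega_j+\omega_{j+1}$ in the bond model. Let
$$v=\sum_j\mathbb E_\mu[\gamma_0\gamma_j]\in(0,\infty).$$

To define the *stationary initial profile*, take $\omega\sim\mu$ and an independent uniform sign $\sigma$. Set $\ell_0(0)=0$ and
$$\ell_0(j+1)-\ell_0(j)=\gamma_j(\omega)-1_{\{\sigma=1,\,j=0\}}+1_{\{\sigma=-1,\,j=-1\}}.$$
In the bond model, set also $\varphi_0(x+\frac12)-\varphi_0(x-\frac12)=2\omega_x-\sigma1_{\{x=0\}}$.

Let $\mathfrak X$ be the stationary TSRM built from standard coalescing Brownian motions. Its definition is recalled in Section 6.

**Theorem A.** *In either model, suppose that the law of the initial profile is the stationary one, or is absolutely continuous with respect to it. Then*
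$$\big(v^{1/3}n^{-2/3}X_{\lfloor nt\rfloor}\big)_{t\ge0}\Longrightarrow(\mathfrak X_t)_{t\ge0}$$
*for the topology of locally uniform convergence.*

In particular, this holds for the walk of [APP], for every $\beta>0$, if $\ell_0$ has i.i.d. integer increments with law proportional to $e^{-\beta k^2/2}$. In that case $v$ is the variance of this law.

In the stationary regime the walk and its local times extend to all $n\in\mathbb Z$. We shall see that for each $z\in\mathbb Z^2$ there is exactly one time $\tau(z)$ at which $(X_n,\ell_n(X_n))=z$. Call $\lambda_z=\ell_{\tau(z)}$ the *line* through $z$. For $z=(x,h)\in\mathbb R^2$ put
$$z_L=([xL],\lfloor h\sqrt{vL}\rfloor),\qquad \Lambda^L_z(y)=\frac{\lambda_{z_L}([yL])}{\sqrt{vL}}\quad(y\ge x),$$
where $[\cdot]$ rounds towards zero.

**Theorem B (joint Ray–Knight theorem).** *In the stationary regime, any finite family $(\Lambda^L_z)$ converges in law, as $L\to\infty$, to coalescing standard Brownian motions started from the points $z$.*

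The zero initial profile is singular with respect to the stationary one and is not covered. We also do not prove convergence of moments, although Fatou's lemma gives $\liminf n^{-4/3}\mathbb EX_n^2>0$.

### 1.3. Method

The starting point is that, in suitable coordinates, a one-sided excursion of the walk preserves $\mu$ exactly (Lemma 2). This is an analogue of Burke's theorem for queues. We use it twice.

In Section 3 we stack up such excursions to shield the right half-line from the left one. This restores independence in the space variable in the limit. In Section 4 we exchange a change of the initial profile for one extra excursion. This gives an integration by parts formula, which shows that distinct lines decorrelate. Section 5 identifies the limiting lines, and Section 6 recovers the walk from them, following the strategy of [KP].

Constants $c,C>0$ may change from line to line. Unmarked norms are $L^2$ norms.

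## 2. The stationary walk

Fix an even $r\ge2$ with $A(k)=0$ for $|k|>r$. We use the following standard facts.

- **(G1)** $\mu$ is invariant under translations, reflection and change of sign. The conditional law on a finite set, given the rest, is proportional to $e^{-H}$. Given $r$ consecutive coordinates, the two sides are independent.
- **(G2)** $\omega_0$ has Gaussian tails.
- **(G3)** The joint law of $\omega|_{(-\infty,0]}$ and $\omega|_{[n,\infty)}$ is within $Ce^{-cn}$ of the product law in total variation.

Indeed, apply the Fejér–Riesz factorization to $\hat A-c$ for small $c$. It writes $H$ as a sum of terms $h(u,u')\ge c'(|u|^2+|u'|^2)$ over consecutive blocks $u,u'$ of length $r$. The transfer matrix $e^{-h}$ is strictly positive and Hilbert–Schmidt. So it has a spectral gap, and positive leading eigenvectors with Gaussian decay.

By the limit theory for mixing sequences, the sums $\sum_{0\le j<L}\gamma_j$ satisfy Donsker's theorem. They have variance $vL+o(L)$ and fourth moment $O(L^2)$. Conditioning on every second block shows that $v>0$.

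### The walk in terms of turns

Put $\pi_x=\delta_{x-1}+\delta_x$ in the site model and $\pi_x=\delta_x$ in the bond model. In both cases $\gamma(\pi_x)=\delta_{x-1}+\delta_x$. Consider the Markov chain $(\omega^n,X_n,\sigma_n)$, started from $(\omega,0,\sigma)$, with two moves:
$$(\omega,x,\sigma)\to\begin{cases}(\omega,\ x+\sigma,\ \sigma)&\text{(straight step)},\\ (\omega-\sigma\pi_x,\ x-\sigma,\ -\sigma)&\text{(turn)}.\end{cases}$$
The odds of a turn against a straight step are
$$e^{H(\omega)-H(\omega-\sigma\pi_x)}=\exp\langle\pi_x,A*(\sigma\omega-\tfrac12\pi_x)\rangle.\tag{1}$$

Inspection of the two moves shows that, for all $n$,
$$\ell_n(j+1)-\ell_n(j)=\gamma_j(\omega^n)-1_{\{\sigma_n=1,\,j=X_n\}}+1_{\{\sigma_n=-1,\,j=X_n-1\}}.\tag{2}$$
In the bond model it also shows that $\varphi_n(x+\frac12)-\varphi_n(x-\frac12)=2\omega^n_x-\sigma_n1_{\{x=X_n\}}$. Hence the exponent in (1) equals
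$$\sigma\big[(A*\ell_n)(x+1)-(A*\ell_n)(x-1)\big]\quad\text{or}\quad\tfrac\sigma2\big[(A*\varphi_n)(x+\tfrac12)-(A*\varphi_n)(x-\tfrac12)\big]$$
respectively. So $X$ is the walk of Section 1. For related links between self-repelling walks and lifted Markov chains, see [M, EL].

We call $\omega^n$ the *field*. A step from $x$ reads only its coordinates in $[x-r-1,x+r]$, and changes only coordinates in $\{x-1,x\}$. The law of the walk together with its profiles is invariant under $x\mapsto-x$.

Let $\bar\mu$ be the product of $\mu$ and counting measure on the pairs $(x,\sigma)$. Let $\xi_n=(\omega^n_{X_n+\cdot},\sigma_n)$ and $Z_n=(X_n,\ell_n(X_n))$.

**Lemma 1.** *The measure $\bar\mu$ is invariant, and $(\xi_n)$ is stationary and ergodic. Extend it to $n\in\mathbb Z$. Then $n\mapsto Z_n$ is almost surely a bijection $\mathbb Z\to\mathbb Z^2$. If $\tau$ is its inverse, then $(\xi_{\tau(z)+n})_n$ has the law of $(\xi_n)_n$ for each $z$.*

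*Proof.* The states $(\omega,x,+)$ and $(\omega-\pi_x,x,-)$ are both sent to $(\omega,x+1,+)$ or $(\omega-\pi_x,x-1,-)$, with probabilities in the ratio $e^{-H(\omega)}:e^{-H(\omega-\pi_x)}$. By (G1), this proves invariance, and hence stationarity.

An invariant function of $\xi$ is unchanged by both moves. By straight steps and (G3) it depends only on $\sigma$, and by turns it is constant. This proves ergodicity.

The increments $\sigma_n$ of $X$ are ergodic and centred. By the recurrence theorem for such sums [At], every visited site is visited infinitely often in both time directions.

The increments of $Z$ are functions of the stationary sequence $\xi$. So for every event $E$,
$$\sum_n\mathbb P(Z_n=z,\ \xi_{n+\cdot}\in E)=\sum_n\mathbb P(Z_{-n}=-z,\ \xi\in E).$$
This proves the last assertion whenever $z$ and $-z$ are almost surely visited, in particular for $z=(0,k)$. Thus the law of $\lambda_{(0,k)}(x+1)-\lambda_{(0,k)}(x)$ does not depend on $k$. If exactly one of $x,x+1$ were ever visited, this difference would diverge as $k\to\infty$. So all sites are visited, and the lemma follows. ∎

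Consequently the family of lines is invariant in law under translations of $\mathbb Z^2$, and $\lambda_{(x,h)}(x+\cdot)-h$ has the law of $\ell_0$. Since $\ell_n$ increases with $n$, any two lines are ordered, and
$$\tau(x',h')\le\tau(z)\iff h'\le\lambda_z(x').\tag{3}$$

The difference $\Lambda^L_{(x,h+\eta)}(y)-\Lambda^L_{(x,h-\eta)}(y)$ is nonnegative and has mean $2\eta+o(1)$. Therefore, for arbitrary random variables $U_L\to0$ in probability,
$$\Lambda^L_{(x,h+U_L)}(y)-\Lambda^L_{(x,h)}(y)\to0\quad\text{in probability.}\tag{4}$$

Write $\tau_k=\tau(0,k)$ and $T_y=\min\{n\ge0:X_n=y\}$. Let $\mathcal F_n$ be generated by the initial state and the first $n$ steps.

## 3. Excursions and decoupling

An *excursion above $x$* is the chain started from $(\omega,x+1,+)$ and stopped when it hits $x$. It reads only coordinates $\ge x-r$ and changes only coordinates $\ge x$.

**Lemma 2.** *Let $\omega\sim\mu$, and let $\omega'$ be the field at the end of an excursion above $x$.*

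1. *The field $\omega'$ has law $\mu$. Hence, given $\omega|_{[x-r,x)}$, the fields $\omega|_{[x,\infty)}$ and $\omega'|_{[x,\infty)}$ have the same conditional law.*
2. *The expected occupation measure of the states before the end of the excursion is at most $\bar\mu$.*
3. *The number of visits to $y\ge x+2$ is $2+\sum_{x\le j<y}\gamma_j(\omega'-\omega)$.*

*Proof.* Let $S$ be the set of states with position $>x$, let $P_S$ be the kernel killed outside $S$, and let $\nu=\mu\otimes\delta_{(x+1,+)}$. Invariance gives $\bar\mu|_S=\nu+(\bar\mu|_S)P_S$. Iterating gives $\sum_n\nu P_S^n\le\bar\mu|_S$, which is part 2.

Applying one more step shows that the law of $\omega'$ is at most $\mu$. The excursion is finite by Lemma 1, so equality holds.

For part 3, subtract (2) at the start of the excursion from (2) at its end, and sum over $j<y$. ∎

### Piles

Fix $a\ge1$ and a large integer $w$. Set
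$$p=w^{-1/10},\qquad k=\lfloor w/(r+2)\rfloor,\qquad a_i=a+(i-1)(r+2).$$
Let $B_1,\dots,B_k$ be independent Bernoulli($p$) variables.

The *pile* is the following sequence of excursions. Start with the field $\omega$. For $i=1,\dots,k$ in turn, if $B_i=1$, run an excursion above $a_i+r$ in the current field. The pile uses only $\omega|_{[a,\infty)}$ and its own independent randomness.

By Lemma 2, the field has law $\mu$ after each stage. For $y\ge a+w$, the number of visits of the pile to $y$ is
$$N(y)=2\sum_iB_i+\sum_{a\le j<y}\gamma_j(\omega^{\rm final})-\sum_{a\le j<y}\gamma_j(\omega).$$
Each of the three terms has variance at most $C(y-a)$. By Chebyshev's inequality,
$$\mathbb P(N(y)\le pk)\le C(y-a)\,w^{-9/5}.\tag{5}$$

We couple the walk to the pile by a Doeblin splitting, as in the coin-tossing construction of [CZ]. *Attempt $i$* begins at the first visit to $a_i$ after attempt $i-1$ has ended; attempt 1 begins at $T_a$. Let $q$ be the conditional probability that the next $r+1$ steps are straight.

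- If $q<p$, the coupling *breaks*, and the walk continues with fresh randomness.
- If $q\ge p$ and $B_i=1$, the walk takes $r+1$ straight steps. It then performs an excursion above $a_i+r$, using the randomness of the corresponding excursion of the pile.
- If $q\ge p$ and $B_i=0$, the next $r+1$ steps are drawn from $(\mathcal L-p\,\delta_{\rm straight})/(1-p)$, where $\mathcal L$ is their conditional law.

Between attempts the walk uses fresh randomness. This produces a walk with the correct law.

Before attempt $i$, all steps outside the pile's excursions are taken from sites $<a_i$. By induction, when attempt $i$ begins, the walk and the pile have the same field on $[a_i,\infty)$. So they perform the same excursion. We have shown:

> **(P)** Until the coupling breaks or the last attempt ends, the walk visits $[a+w,\infty)$ only while following the excursions of the pile, in order. During these excursions the two fields agree on $[X_n-r-1,\infty)$.

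If $a>r+1$, we can run the mirror-image coupling on the negative half-line at the same time, with independent randomness. Attempts on the two sides do not overlap in time.

To control breaking, let $R(\omega,x)=\max\{|\omega_i|:x-r-1\le i\le x+2r\}$, $R_n=R(\omega^n,X_n)$ and $u(w)=(\log w)^{2/3}$. By (1), $q\ge e^{-C(1+R_n)}$. So for large $w$ the coupling can break only at a time when $R_n>u(2w)$.

By (G2), $\mu(R(\cdot,0)>u(w))\le Cw^{-10}$. Lemma 1 and a union bound give
$$\mathbb P\big(R_{\tau(z)}>u(w)\text{ for some }z\in[-w^4,w^4]^2\big)\le C/w.\tag{6}$$

**Lemma 3.** *The variables $R_{T_y}$, $y\ge1$, form a tight family.*

*Proof.* Let $E_w$ be the event that $R_n>u(w)$ at some time $0\le n\le T_y$ with $X_n\ge y-w$.

Suppose first that $y\le2w$. By Chebyshev's inequality, outside an event of probability $C/w$, both $|\ell_0|$ and $|\lambda_{(0,w^2)}-w^2|$ are less than $w^2/2$ on $[-w,2w]$. Then $T_y<\tau_{w^2}$, and all points $Z_n$ relevant to $E_w$ lie in the box of (6). So $\mathbb P(E_w)\le C/w$.

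Suppose next that $y>2w$, and use the pile with $a=y-2w$. Outside $E_{2w}$, the coupling does not break up to time $T_y$. If moreover $N(y)>0$, then $T_y$ occurs before the last attempt ends. By (P), $E_w$ then requires a state of the pile with position in $[y-w,y]$ and $R>u(w)$. By Lemma 2(2), the expected number of such states is at most $Cw^2w^{-10}$. With (5), this gives
$$\mathbb P(E_w)\le\mathbb P(E_{2w})+Cw^{-4/5}.$$

Iterate until the first case applies. We get $\mathbb P(R_{T_y}>u(w))\le\mathbb P(E_w)\le Cw^{-4/5}$, uniformly in $y$. ∎

**Lemma 4 (decoupling).** *Fix $x_0\in\mathbb R$ and finitely many triples $(x,h,y)$, each of left type ($x\le y<x_0$) or right type ($x_0<x\le y$). There are random variables $U_L^\pm\to0$ in probability such that the joint law of*
$$\big(\Lambda^L_{(x,h+U_L^-)}(y)-U_L^-\big)_{\rm left}\quad\text{and}\quad\big(\Lambda^L_{(x,h+U_L^+)}(y)-U_L^+\big)_{\rm right}$$
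*is within $o(1)$ of a product law in total variation.*

*Proof.* By translation invariance, move the origin to $([x_0L],-\lfloor L^{0.6}\rfloor)$. In lattice units, the abscissae of the triples are now of order $L$, with sign given by their type. Their heights are $(1+o(1))L^{0.6}$.

Use both piles with $a=w=\lfloor L^{0.9}\rfloor$. Put $U_L^\pm=\ell_0(\pm w)/\sqrt{vL}$, which tends to $0$ in probability.

When attempt $i$ begins, the earlier visits to $a_i$ all belong to excursions of the pile. By Lemma 2, their mean number is at most $2k$. So with probability $1-o(1)$ all attempts begin in the box of (6), and neither coupling breaks.

Consider a right triple $(x,h,y)$ in lattice units. The line through $(x,h+\ell_0(w))$ is the profile at the $j$-th visit to $x$, where $j=h+\ell_0(w)-\ell_0(x)$. Since $pk$ is of order $L^{0.81}$, (5) shows that $1\le j\le N(x)$ with probability $1-o(1)$.

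The value of this line at $y$, minus $\ell_0(w)$, equals $\ell_0(y)-\ell_0(w)$ plus the number of visits to $y$ up to that time. By (P), with probability $1-o(1)$ this is a fixed function of $\omega|_{[w,\infty)}$ and the randomness of the right pile. The same holds on the left. Now apply (G3). ∎

## 4. Integration by parts

In this section write
$$F_h=\lambda_{(0,h)}(L)-h.$$
This is a fixed function of the state at time $\tau_h$, and $(F_h)$ is stationary. For $h\ge0$, the variable $F_h+h-F_0$ is nonnegative with mean $h$. Interpolating between $L^1$ and $L^4$ gives
$$\|F_h-F_0\|^2\le C h^{2/3}L^{2/3}.\tag{7}$$

Our aim is the following proposition.

**Proposition 5.**

1. *We have $\lim_{\delta\downarrow0}\limsup_{L\to\infty}\mathbb P(T_L<\tau_{\lceil\delta\sqrt L\rceil})=0$.*
2. *There are $c_0,K_0>0$ such that $\|F_h-F_0\|^2\ge c_0L$ for all large $L$ and all $h\ge K_0\sqrt L$.*
3. *For every $\varepsilon>0$ there is $C_\varepsilon$ such that $\#\{h\ge0:|\mathbb E[F_0F_h]|>\varepsilon L\}\le C_\varepsilon\sqrt L$ for all large $L$.*

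We first show that almost all of the variance of the slope can be reversed by the moves $\pm\pi_x$.

**Lemma 6.** *For every $\varepsilon\in(0,v)$ there are an interval $I$ of $n$ sites, an involution $\theta$ of $\mathbb Z^I$, and a finitely supported $f:\mathbb Z^I\to\mathbb R$ such that:*

1. *$\theta$ preserves $H$, whatever the coordinates outside $I$;*
2. *$\alpha-\theta\alpha$ is an integer combination of vectors $\pi_x$ supported in $I$;*
3. *$f\circ\theta=-f$, and $\sum_j\gamma_j(\alpha-\theta\alpha)=2f(\alpha)$ whenever $f(\alpha)\neq0$;*
4. *$\mathbb E_\mu f^2\ge(v-\varepsilon)(n+3r+1)$.*

*Proof.* Let $I$ consist of consecutive blocks of length $r$. If $\alpha$ vanishes on at least two blocks, let $J$ be the interval strictly between the first and the last such block. Otherwise let $J=\emptyset$. Let $\theta$ reverse the order of the coordinates in $J$ and change their signs.

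This is an involution. It preserves $H$ because $A$ is even and $J$ is bordered by $r$ zeros on each side.

Part 2 is trivial in the bond model. In the site model, the integer combinations in question are the integer vectors on $I$ with alternating sum zero. Since $|J|$ is even, $\theta$ preserves the alternating sum.

Put $f(\alpha)=\kappa\,1_{\{\max|\alpha_i|\le B\}}\sum_{i\in J}\alpha_i$, with $\kappa=1$ in the site model and $\kappa=2$ in the bond model. Part 3 is clear.

By ergodicity, $|I\setminus J|$ is tight as $n\to\infty$. So $\kappa n^{-1/2}\sum_J\omega_i$ converges in law to $N(0,v)$. Fatou's lemma gives part 4 for large $n$ and then large $B$. ∎

Put $d=n+3r+1$. For $1\le j\le L/d$, define the disjoint windows $[a_j,b_j]=[(j-1)d+1,\,jd]$, with cores $I_j=[a_j+2r,\,b_j-r)$ of $n$ sites. Let $f_j=f(\omega|_{I_j})$.

Let $\mathcal G_j$ be generated by $\sigma$, the path up to $T_{a_j}$, and the initial coordinates $\omega_i$ with $i<b_j$, $i\notin I_j$. For $K>0$ and $k\ge1$, put
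$$G_j=\big\{|\omega_i^{T_{a_j}}|\le K\text{ for all }i\in[a_j-r-1,b_j)\setminus I_j\big\},\qquad \chi_j^k=1_{G_j}1_{\{T_{a_j}<\tau_k\}}.$$
Both are $\mathcal G_j$-measurable. Coordinates $\ge a_j$ are unchanged at time $T_{a_j}$. So Lemma 3 gives
$$\sup_j\mathbb P(G_j^c)\to0\qquad(K\to\infty).\tag{8}$$

The next lemma replaces $f_j$, a function of the initial profile, by a martingale in the steps of the walk.

**Lemma 7.** *There are random variables $m_j$ and a constant $C=C(A,f,K)$ with the following properties.*

1. *The variable $m_j$ is the limit of an $L^2$-bounded $(\mathcal F_n)$-martingale started at $0$. This martingale moves only at steps taken from $[a_j,b_j]$, between $T_{a_j}$ and the next visit to $0$. Moreover $\mathbb E[m_j^2\mid\mathcal G_j]\le C$.*
2. *For all $h\ge k\ge1$,*
$$\mathbb E[\chi_j^kf_jF_h]=\mathbb E[\chi_j^km_jF_h].$$

*Proof.* Drop the index $j$. Set $m=0$ off $G$. On $G$, condition on $\mathcal G$.

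The walk has not read the coordinates in $I$ or to its right before $T_a$. So by (G1), $\omega|_I$ has its Gibbs conditional law $\nu$, which is $\theta$-invariant. On $G$ there are only finitely many possibilities for $\nu$. Let $\mathbb P_\alpha$ denote the further conditioning on $\omega|_I=\alpha$. Under $\mathbb P_\alpha$, the law of $\omega|_{[b,\infty)}$ is $\mu(\cdot\mid\omega|_{[b-r,b)})$, whatever $\alpha$ is.

Fix $\alpha$, and $x$ with $\pi_x$ supported in $I$. We compare two ways of forcing some of the steps after $T_a$.

- **First scheme.** Start with core $\alpha+\pi_x$. Force straight steps from $a$ to $x+1$.
- **Second scheme.** Start with core $\alpha$. Force straight steps from $a$ to $b+1$. Let the walk run freely until it hits $b$. Force straight steps back to $x$, and force a turn there.

Both schemes end at $x+1$ with direction $+$ and core $\alpha+\pi_x$, and with the same other coordinates to the left of $b$. By Lemma 2(1), the fields on $[b,\infty)$ have the same law. Neither scheme visits $0$. By the Markov property, on $\{T_a<\tau_h\}$ the variable $F_h$ *has the same law under the two schemes*.

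Let $D_1,D_2$ be the densities of the two schemes with respect to $\mathbb P_{\alpha+\pi_x}$ and $\mathbb P_\alpha$. Each is the product, over at most $2d$ forced steps, of the indicator that the step is as prescribed divided by its conditional probability. The partial products form a martingale which starts at $1$ and moves only at the steps allowed in part 1.

The second moment of $D_i$ is the expectation of $D_i$ under the corresponding scheme. The forced steps read coordinates bounded in terms of $K$ and $\alpha$, together with the coordinates in $[b,b+r]$ before and after the free excursion. The latter have Gaussian tails, by (G2) and Lemma 2(1). So (1) and the Cauchy–Schwarz inequality bound these second moments by a constant $C(\alpha,K)$.

Let $V(\alpha)=\mathbb E_\alpha F_h$. On $\{T_a<\tau_h\}$ we have shown $\mathbb E_{\alpha+\pi_x}[F_hD_1]=\mathbb E_\alpha[F_hD_2]$, that is,
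$$V(\alpha+\pi_x)-V(\alpha)=\mathbb E\Big[F_h\Big(\frac{1_{\{\omega|_I=\alpha\}}}{\nu(\alpha)}(D_2-1)-\frac{1_{\{\omega|_I=\alpha+\pi_x\}}}{\nu(\alpha+\pi_x)}(D_1-1)\Big)\,\Big|\,\mathcal G\Big].\tag{9}$$
On the other hand, antisymmetry of $f$ gives
$$\mathbb E[fF_h\mid\mathcal G]=\tfrac12\sum_\alpha\nu(\alpha)f(\alpha)\big(V(\alpha)-V(\theta\alpha)\big).$$

This sum is finite. By Lemma 6(2), each difference in it telescopes into finitely many differences of the form (9). Let $m$ be the resulting linear combination of the variables multiplying $F_h$ in (9). It does not depend on $h$ or $k$, and it has all the stated properties. ∎

*Proof of Proposition 5.* Put
$$S_k=\sum_j\chi_j^kf_j,\qquad M_k=\sum_j\chi_j^km_j,\qquad s_k=\sum_j\mathbb E\chi_j^k.$$

Applying $\theta$ in $I_j$ preserves the conditional law of $\omega|_{I_j}$ given $\mathcal G_j$ and all the other initial coordinates. It changes $f_j$ to $-f_j$ and, where $f_j\neq0$, changes $F_0$ to $F_0-2f_j$. Also, $\chi_i^kf_i$ is $\mathcal G_j$-measurable for $i<j$. Hence
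$$\mathbb E[S_kF_0]=\sum_j\mathbb E[\chi_j^kf_j^2]=\|S_k\|^2.\tag{10}$$
On $G_j$, the quantity $\mathbb E[f_j^2\mid\mathcal G_j]$ is bounded below. So $\|S_k\|^2\ge cs_k$.

The martingales for different windows never move at the same step, so they are orthogonal. Thus $\|M_k\|^2\le Cs_k$. Moreover, $M_k$ is $\mathcal F_{\tau_k}$-measurable and $\mathbb E[M_k\mid\mathcal F_0]=0$.

For $h\ge k$, Lemma 7 and (10) give
$$\|S_k\|^2=\mathbb E[(S_k-M_k)(F_0-F_h)]\le C\|S_k\|\,\|F_0-F_h\|.$$
Therefore
$$\lfloor L/d\rfloor\Big(\mathbb P(T_L<\tau_k)-\sup_j\mathbb P(G_j^c)\Big)\le s_k\le C(f,K)\,\|F_h-F_0\|^2.\tag{11}$$

*Part 1.* Fix $f$. Take $h=k=\lceil\delta\sqrt L\rceil$ in (11) and use (7). Let $L\to\infty$, then $\delta\to0$, then $K\to\infty$, using (8).

*Part 2.* If $T_L>\tau_k$, then $F_0-F_k=k$. Hence
$$\mathbb P(T_L>\tau_k)\le CL/k^2.\tag{12}$$
Take $k=\lceil K_0\sqrt L\rceil$ in (11), with $K$ and $K_0$ large.

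*Part 3.* By (10), $\|F_0-S_k\|^2=\|F_0\|^2-\sum_j\mathbb E[\chi_j^kf_j^2]$. Choose $f$ by Lemma 6(4), then $K$ by (8), then $k=\lceil K_1\sqrt L\rceil$ by (12). This makes $\|F_0-S_k\|^2/L$ as small as we wish for large $L$. So we can arrange that, for all $h\ge k$,
$$|\mathbb E[F_0F_h]|\le\tfrac12\varepsilon L+|\mathbb E[S_kF_h]|=\tfrac12\varepsilon L+|\mathbb E[M_kF_h]|.$$

Let $e_h=\|\mathbb E[F_h\mid\mathcal F_0]\|^2\le CL$. The strong Markov property and Lemma 1 give $\|\mathbb E[F_h\mid\mathcal F_{\tau_k}]\|^2=e_{h-k}$. Hence
$$\mathbb E[M_kF_h]^2\le\|M_k\|^2\,\big\|\mathbb E[F_h\mid\mathcal F_{\tau_k}]-\mathbb E[F_h\mid\mathcal F_0]\big\|^2\le CL\,(e_{h-k}-e_h).$$
The sum over $h\ge k$ telescopes and is at most $CL^2k$. So at most $Ck/\varepsilon^2$ values $h\ge k$ have $|\mathbb E[M_kF_h]|>\varepsilon L/2$. Adding the $k$ values $h<k$ completes the proof. ∎

## 5. Proof of Theorem B

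Let $\mathbb D\subset\mathbb R$ be a countable field containing the coordinates of the given points. Each $\Lambda_z^L$ converges to a standard Brownian motion started from $z$. So the family indexed by $\mathbb D^2$ is tight. Let $(\Lambda_z)$ be a subsequential limit. Its lines do not cross.

Let $\mathcal H_t$ be generated by all these lines up to abscissa $t$. By path continuity, $\mathcal H_t=\bigvee_{s<t}\mathcal H_s$. Lemma 4 and (4) therefore show that $\mathcal H_t$ is independent of the lines starting at abscissae $\ge t$.

**The covariance function.** Fix $\delta\in\mathbb D$, $\delta>0$, and define $F_h$ with $\lfloor\delta L\rfloor$ in place of $L$. By (7), the functions
$$h\mapsto\mathbb E[F_0F_{\lfloor h\sqrt{vL}\rfloor}]/(v\delta L),\qquad h\ge0,$$
are asymptotically equicontinuous. By the fourth moment bound, they converge along our subsequence at the points of $\mathbb D$. So they converge everywhere to a continuous function $C_\delta$ with $|C_\delta|\le1$.

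By translation invariance of the discrete lines, the increments over $[t,t+\delta]$ of $\Lambda_{(t,k)}$ and $\Lambda_{(t,k')}$ have covariance $\delta C_\delta(|k-k'|)$. Proposition 5(2), and Proposition 5(3) with Fatou's lemma, give constants independent of $\delta$ such that
$$C_\delta(h)\le1-c\quad\text{for }h>C\sqrt\delta,\qquad\quad \mathrm{Leb}\{h:|C_\delta(h)|>\varepsilon\}\le C(\varepsilon)\sqrt\delta.\tag{13}$$

**The martingale property.** Let $\Lambda$ be one of the lines, and let $t\in\mathbb D$ be in its domain. For rational $\eta>0$, let $k=\eta(\lfloor\Lambda(t)/\eta\rfloor-1)$. Then
$$\Lambda_{(t,k)}\le\Lambda\le\Lambda_{(t,k+3\eta)}\quad\text{on }[t,\infty).$$

The variable $k$ is $\mathcal H_t$-measurable. By independence, the two outer lines differ by $3\eta$ in mean, and their increments over $[t,t+\delta]$ are $N(0,\delta)$ given $\mathcal H_t$. As $\eta\to0$, these increments converge to that of $\Lambda$ in probability, and hence in $L^2$.

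It follows that every line is an $(\mathcal H_t)$-Brownian motion. It also follows that, for two lines with $\Delta_t=|\Lambda(t)-\Lambda'(t)|$,
$$\mathbb E\big[(\Lambda(t+\delta)-\Lambda(t))(\Lambda'(t+\delta)-\Lambda'(t))\mid\mathcal H_t\big]=\delta\,C_\delta(\Delta_t).\tag{14}$$
Both statements extend from $t\in\mathbb D$ to real $t$ by approximation from below.

**The bracket.** By the Kunita–Watanabe inequality, $d\langle\Lambda,\Lambda'\rangle_t=\rho_t\,dt$ with $\rho$ adapted and $|\rho|\le1$. By (14) and Lebesgue's differentiation theorem,
$$C_\delta(\Delta_t)=\mathbb E\Big[\frac1\delta\int_t^{t+\delta}\rho_s\,ds\,\Big|\,\mathcal H_t\Big]\longrightarrow\rho_t\qquad(\delta\to0)$$
in $L^1(dt\otimes\mathbb P)$ on bounded intervals.

The first bound in (13) gives $\rho_t\le1-c$ on $\{\Delta_t>0\}$. So $d\langle\Lambda-\Lambda'\rangle_t\ge2c\,dt$ there. By the occupation time formula, the finite measure
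$$\mathbb E\int_{t_0}^{t_1}1_{\{\Delta_t\in\,\cdot\,,\ \Delta_t>0\}}\,dt$$
is absolutely continuous. The second bound in (13) says that $C_\delta\to0$ in Lebesgue measure, hence also in this measure. Therefore $\rho_t=0$ almost everywhere on $\{\Delta_t>0\}$.

Finally, $\Lambda-\Lambda'$ is a continuous martingale which does not change sign. So it stays at $0$ once it reaches $0$. Thus the lines are Brownian motions in a common filtration, orthogonal until they meet and equal afterwards. Lévy's characterization, applied between successive starting and meeting times, identifies them as coalescing Brownian motions. ∎

## 6. Proof of Theorem A

### The limit process

We recall the stationary TSRM from [TW]; see also [D, §2]. Take coalescing standard Brownian motions $\Lambda_z$ from the points $z=(x,h)$ of the plane. Extend each one to the left of $x$ by its dual line, which crosses no forward line. Put
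$$\mathcal T(z)=\int_{\mathbb R}(\Lambda_z-\Lambda_0)(y)\,dy.$$
The TSRM is a continuous process with the following almost sure properties.

- The times $\mathcal T(z)$, $z\in\mathbb Q^2$, are distinct, and the nonnegative ones are dense in $[0,\infty)$.
- If $z=(x,h)\in\mathbb Q^2$ and $\mathcal T(z)\ge0$, then $\mathfrak X_{\mathcal T(z)}=x$, and the occupation density of $\mathfrak X$ at time $\mathcal T(z)$ is $\Lambda_z-\Lambda_0$.

### Visiting times and merging

**Lemma 8.** *For finitely many $z$, the variables $\tau(z_L)/(\sqrt vL^{3/2})$ converge in law to $\mathcal T(z)$, jointly with the lines.*

*Proof.* Since $Z$ is a bijection,
$$\tau(z_L)=\sum_{z'\in\mathbb Z^2}\big(1_{\{\tau(z')\le\tau(z_L)\}}-1_{\{\tau(z')\le0\}}\big).\tag{15}$$

We first restrict this sum to a box. The variables $\lambda_{z_L}(0)/\sqrt L$ are tight. So with probability close to $1$, $\tau(z_L)$ lies in $[\tau_{-k},\tau_k]$, where $k=\lceil K\sqrt L\rceil$ and $K$ is large. By Proposition 5(1), translation invariance and reflection, the walk stays in $[-ML,ML]$ during this period with probability close to $1$ when $M$ is large. Its height lies between $\lambda_{(0,-k)}$ and $\lambda_{(0,k)}$. So, outside an event of arbitrarily small probability, only the points of a fixed rescaled box contribute to (15).

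By (3), the order of the visits to two points is decided by whether the forward line of the left point passes above or below the right point. The same rule expresses $\mathcal T(z)$ as the integral corresponding to (15), because dual and forward lines do not cross. In the limit, ties have probability zero for points with different abscissae.

Approximate the normalized sum over the box, and the integral over the box, by averages over $N$ independent uniform points. The $L^2$ error is $O(N^{-1/2})+o(1)$. For fixed $N$, Theorem B gives joint convergence. Let $N\to\infty$, and then let the box increase to $\mathbb R^2$. ∎

The next lemma rules out long excursions of negligible duration.

**Lemma 9.** *Let $z=(x,h)$, $z'=(x',h')$ and $\max(x,x')<y<y'$. Then*
$$\lim_{\eta\downarrow0}\limsup_{L\to\infty}\mathbb P\big(|\Lambda^L_z(y)-\Lambda^L_{z'}(y)|\le\eta,\ \Lambda^L_z(y')\ne\Lambda^L_{z'}(y')\big)=0.$$

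*Proof.* Let $y''=y+\eta^3$. Apply Lemma 4 with $x_0\in(y,y'')$, the left triple $(x,h,y)$, and the right triples $(y'',k\pm5\eta,y')$. Here $k$ runs over a large finite subset of $\eta\mathbb Z$.

Let $k^*$ be the left variable of Lemma 4, rounded down to $\eta\mathbb Z$. By tightness, we can choose the subset so that it contains $k^*$ with probability at least $1-\eta$. Let $E_k$ be the event that the lines from $(y'',k\pm5\eta+U_L^+)$ differ at $y'$.

Use (4), and Chebyshev's inequality for the increments over $[y,y'']$. Outside an event of probability $C\eta+o(1)$, the event in the statement forces both $\Lambda_z^L(y'')$ and $\Lambda_{z'}^L(y'')$ to lie within $4\eta$ of $k^*$, with $|U_L^+|<\eta/2$. Since lines are ordered, it then forces $E_{k^*}$.

By Lemma 4, this has probability at most $\max_k\mathbb P(E_k)+o(1)$. Up to probability $o(1)$, $E_k$ implies that the walk reaches $[y'L]$ between its visits to the deterministic points $(y'',k-6\eta)_L$ and $(y'',k+6\eta)_L$. By translation invariance and Proposition 5(1), the limit superior of this probability tends to $0$ with $\eta$, uniformly in $k$. ∎

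### Convergence under the stationary law

Let $X^L_s=L^{-1}X_{\lfloor s\sqrt vL^{3/2}\rfloor}$, and fix $t,\varepsilon>0$. By continuity of $\mathfrak X$ and density of the times $\mathcal T(z)$, there is a finite set $Q\subset\mathbb Q^2$ with the following properties. It contains $0$ and is symmetric under $x\mapsto-x$. With probability at least $1-\varepsilon$, the interval $[0,t+1]$ is covered by intervals $[\mathcal T(z),\mathcal T(z')]$, between consecutively visited points of $Q$, on each of which $\mathfrak X$ oscillates by less than $\varepsilon$.

For such a pair, $x'<x+\varepsilon$, and the occupation density at $x+\varepsilon$ does not grow during the interval. So $\Lambda_z(x+\varepsilon)=\Lambda_{z'}(x+\varepsilon)$.

Use Skorokhod's representation for the lines and times indexed by $Q$. By Lemma 9, outside an event of probability $o(1)$, all these pairs satisfy $\Lambda^L_z(x+2\varepsilon)=\Lambda^L_{z'}(x+2\varepsilon)$. This says that the walk does not visit $[(x+2\varepsilon)L]$ between $\tau(z_L)$ and $\tau(z'_L)$.

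Let $Y^L_s$ be the abscissa of the point $z\in Q$ for which $z_L$ was visited most recently at rescaled time $s$. We have shown that
$$\mathbb P\big(X^L\le Y^L+2\varepsilon\text{ on }[0,t]\big)\ge1-\varepsilon-o(1).$$
By reflection symmetry, the same bound holds for the event $X^L\ge Y^L-2\varepsilon$. By Lemma 8 and continuity of $\mathfrak X$, we also have $\sup_{[0,t]}|Y^L-\mathfrak X|\le2\varepsilon$ with probability at least $1-\varepsilon-o(1)$.

Since $\varepsilon$ is arbitrary, $X^L\Rightarrow\mathfrak X$. Taking $L=\lfloor v^{-1/3}n^{2/3}\rfloor$ gives the stated normalization.

### Absolutely continuous initial laws

We use the classical argument of Eagleson [E]. Let $g(\xi_0)$ be the density of the initial law. Let $\Phi$ be a bounded Lipschitz function of paths on $[0,t]$.

Shifting the sequence $\xi$ by $i$ steps changes $X^L$ by at most $2i/L$. By stationarity,
$$\mathbb E[g(\xi_0)\Phi(X^L)]=\mathbb E\Big[\frac1k\sum_{i=0}^{k-1}g(\xi_i)\,\Phi(X^L)\Big]+O(k/L).$$
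By ergodicity, the average tends to $1$ in $L^1$ as $k\to\infty$. Letting $L\to\infty$ and then $k\to\infty$ shows that the left side tends to $\mathbb E\Phi(\mathfrak X)$. This completes the proof of Theorem A. ∎
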